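\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bs}{\mathbf s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Ob}{\mathcal Ob}
\newcommand{\DT}{\mathcal{DT}}
\newcommand{\vir}{^{\mathrm{vir}}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}

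\title[Donaldson--Thomas invariants of almost complex six-manifolds]{Zero dimensional Donaldson--Thomas invariants\\ of almost complex six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the Hilbert schemes of points of an almost complex six-manifold, together with their virtual cycles, and prove that the MacMahon formula for their degrees holds without integrability. A localized form of the formula holds without compactness as well.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Donaldson--Thomas theory counts sheaves on a threefold by means of virtual cycles \cite{Th,LT,BF1}. Its simplest moduli space is the Hilbert scheme $\Hilb^n(X)$ of $n$ points on a smooth projective threefold $X$, whose virtual cycle has dimension zero. Let
$$M(q)=\prod_{m\geq1}(1-q^m)^{-m}$$
be the MacMahon function. Maulik, Nekrasov, Okounkov and Pandharipande \cite{MNOP} conjectured that
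\begin{equation}\label{mac}
\sum_{n\geq0}\deg[\Hilb^n(X)]\vir\,q^n=M(-q)^{c_3(T_X\otimes K_X)},
\end{equation}
and proved this for toric $X$. Behrend and Fantechi \cite{BF2} proved it for Calabi--Yau threefolds, Levine and Pandharipande \cite{LP} for projective threefolds, and J.~Li \cite{Li} for all compact complex threefolds. The later refinements to $K$--theory \cite{Ok} and to higher rank \cite{FMR} concern algebraic threefolds. As far as we know, Li's is the largest class of closed manifolds for which \eqref{mac} has been established.

The right hand side of \eqref{mac} makes sense for every closed almost complex six-manifold. Likewise Gromov--Witten theory, the counterpart of Donaldson--Thomas theory in \cite{MNOP}, is defined for all closed symplectic manifolds. The left hand side has no immediate meaning there, since a general almost complex manifold has no non-constant local holomorphic functions. In this paper we define it and prove the formula.

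The first task is to construct the space. This can be done in every dimension.

\begin{theo}\label{A}
Let $(X,J)$ be a closed almost complex manifold of real dimension $2d$. The construction of Section~\ref{s1} gives a compact Hausdorff space $X^{[n]}$ and a map
$$\pi\colon X^{[n]}\longrightarrow X^{(n)}=X^n/S_n$$
that is, locally over $X^{(n)}$, topologically isomorphic to the Hilbert--Chow morphism of $\CC^d$. Up to homeomorphisms of its source and target, $\pi$ depends only on $X$, $n$ and the homotopy class of $J$. When $J$ is integrable, it is the Hilbert--Chow morphism of $X$.
\end{theo}

\begin{theo}\label{B}
Let $X$ be a closed almost complex six-manifold. Then $X^{[n]}$ carries an obstruction sheaf and a normal cone, locally isomorphic to those of $\Hilb^n(\CC^3)$. They define a virtual cycle $[X^{[n]}]\vir\in H_0(X^{[n]},\ZZ)$, which is the usual one when $J$ is integrable. Its degrees satisfy
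$$\sum_{n\geq0}\deg[X^{[n]}]\vir\,q^n=M(-q)^{c_3(T_X\otimes K_X)}.$$
\end{theo}

In particular the formula holds for every closed symplectic six-manifold. For the six-sphere with its octonionic almost complex structure, the series is $M(-q)^2$.

We deduce Theorem~\ref{B} from a statement that does not require $X$ to be compact. Let $s$ be a smooth section of $T_X\otimes K_X$ with compact zero set. Its index $\ind(s)$ is the signed number of zeros of a transversal, compactly supported perturbation of $s$. If $X$ is closed, then $\ind(s)=c_3(T_X\otimes K_X)$.

\begin{theo}\label{C}
Let $X$ be any almost complex six-manifold and let $s$ be a smooth section of $T_X\otimes K_X$ with compact zero set. Then $s$ determines a localized virtual cycle $[X^{[n]}]\vir_s\in H_0(X^{[n]},\ZZ)$, equal to $[X^{[n]}]\vir$ when $X$ is closed, and
$$\sum_{n\geq0}\deg[X^{[n]}]\vir_s\,q^n=M(-q)^{\ind(s)}.$$
\end{theo}

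Several ideas used here come from earlier work. Voisin \cite{Vo} constructed Hilbert schemes of almost complex four-manifolds by choosing, for each zero-cycle, an integrable complex structure near its support. Grivaux \cite{Gr} studied these spaces further. We take over Voisin's notion of relative complex structure. From Li \cite{Li} we take the smooth families of holomorphic charts, the local nature of the obstruction sheaf and the normal cone, and the representation of virtual cycles by sections of the obstruction sheaf. Our localization is a topological version of the cosection localization of Kiem and Li \cite{KL}. Cosections given by translations are familiar from the reduced theory of abelian threefolds, see \cite{OS}.

Here is the plan of the proof. We group the points of a cycle into small clusters and give each cluster a center $y\in X$. Near the cluster we use the constant complex structure $J_y$ in exponential coordinates at $y$. The conditions imposed on the centers are convex, which yields both the existence of relative complex structures and their uniqueness up to homotopy. The resulting space has charts in $\Hilb^n(\CC^3)$ whose transition maps are holomorphic only along the fibers of $\pi$. We show that this suffices to glue the fundamental classes of the normal cones.

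In the same coordinates, $s(y)$ defines a constant, hence holomorphic, section of $T\otimes K$ near each cluster. Together these give a linear function on the obstruction space. It vanishes on the normal cone, and it is non-zero unless all the points are close to zeros of $s$. The generating series therefore factors over the zeros of $s$, as in the Poincar\'e--Hopf theorem, and equals $F(q)^{\ind(s)}$ for a universal series $F$. The case of $\PP^3$ determines $F$. No other case of \eqref{mac} is used, and no cobordism theory, so this also gives a new proof for complex threefolds.

\subsection{Terminology}

Manifolds are smooth, second countable and without boundary. Points $z\in X^{(n)}$ are viewed as zero-cycles, with support $|z|$. We put
$$I_n=\{(z,x)\in X^{(n)}\times X\mid x\in|z|\}.$$
For a manifold $P$, a map defined on an open subset of $X^{(n)}\times P$ is called smooth if its pull back to $X^n\times P$ is smooth. Smooth partitions of unity exist, by averaging. A \emph{stratum} of $X^{(n)}$ consists of the cycles with a given list of $k$ multiplicities. It is a manifold, locally equal to $X^k$, and is oriented by $J$. For a complex manifold $U$, we write $\Hilb^n(U)$ for the Douady space of subschemes of length $n$.

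We use Borel--Moore homology with integer coefficients. Given a map $C\to S$ to an oriented manifold, the \emph{slice} of a class on $C$ at $p\in S$ is its cap product with the pull back of the orientation class in $H^{\dim S}(S,S-p)$. It is a class on the fiber over $p$. Taking slices commutes with pull back to a complex vector bundle.

We say that $C$ has \emph{pure dimension} $D$ if it is locally homeomorphic to the product of a pure dimensional complex analytic set and a Euclidean space, of total real dimension $D$. The following standard facts hold for classes of degree $D$ on such a space.
\begin{itemize}
\item[(B1)] They form a sheaf on $C$. A class that vanishes on a dense open subset is zero.
\item[(B2)] If $C\to S$ is, locally on $C$, the projection of a product, then a class is determined by its slices.
\item[(B3)] Let $I$ be an open interval and let $(\lambda_t,t)\colon C\times I\to C'\times I$ be the projection of a complex vector bundle. Then the pull back of a class by $\lambda_t$ is independent of $t$.
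\end{itemize}
The last one holds because all slices of a class on $C\times I$ are equal.

\section{Hilbert schemes of almost complex manifolds}\label{s1}

In this section $(X,J)$ is an almost complex manifold of real dimension $2d$, and $s$ is a smooth section of $T_X\otimes K_X$ with compact zero set. If $X$ is closed, one may take $s$ and all the fields below to be zero.

\subsection{Relative complex structures}

\begin{defi}
A \emph{relative complex structure} $\bJ$ consists of an open neighborhood $W$ of $I_n$ in $X^{(n)}\times X$ and a complex structure $J_z$ on each fiber $W_z\subset X$, such that locally on $W$ there are $J_z$--holomorphic coordinates that are smooth in $(z,x)$. A \emph{field} $\bs$ on $\bJ$ is a family of holomorphic sections $s_z$ of $T\otimes K$ on $(W_z,J_z)$, smooth in $(z,x)$. We identify two pairs $(\bJ,\bs)$ that agree near $I_n$. A \emph{path} of pairs is defined in the same way, with the parameter $z$ replaced by $(z,t)\in X^{(n)}\times\RR$.
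\end{defi}

A \emph{linear pair} assigns continuously to each $(z,x)\in I_n$ a complex structure $j$ on $T_xX$ and a vector $\sigma$ in the space $T_xX\otimes\Lambda^dT_x^\vee X$ formed using $j$. Both $(J,s)$ and any pair $(\bJ,\bs)$ give linear pairs, by evaluation at $x$.

\begin{defi}
A homotopy of linear pairs is \emph{admissible} if there is a compact set $A\subset X$ such that, throughout the homotopy, $\sigma(z,x)\neq0$ whenever $x\notin A$. A path of pairs is admissible if the induced homotopy of linear pairs is. We say that $(\bJ,\bs)$ is \emph{subordinate} to $(J,s)$ if their linear pairs are admissibly homotopic.
\end{defi}

\subsection{Existence and uniqueness}

A \emph{center function} is a smooth map $c$ from a neighborhood of $I_n$ to $X$ which, near each point $(z,x)$, is a function of $z$ alone.

\begin{lemm}\label{center}
For every neighborhood $\cN$ of $\{(z,x,x)\}$ in $I_n\times X$, there is a center function with $(z,x,c(z,x))\in\cN$ for all $(z,x)\in I_n$.
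\end{lemm}

When $\cN$ is taken sufficiently small, we say that $c$ is \emph{fine}.

\begin{proof}
Embed $X$ as a closed submanifold of $\RR^N$, and let $r$ be a smooth retraction of a tubular neighborhood onto $X$. Choose a continuous function $\epsilon>0$ on $I_n$ such that $|v-x|<\epsilon(z,x)$ implies that $r(v)$ is defined and $(z,x,r(v))\in\cN$.

Given a cycle $z_a$, let $U_a$ be a union of disjoint neighborhoods of the points of $|z_a|$. Let $c_a\colon U_a\to\RR^N$ send each of these neighborhoods to its point. For $z$ in a small neighborhood $V_a$ of $z_a$ we have $|z|\subset U_a$, and $|c_a(x)-x|<\epsilon(z,x)$ for $x\in|z|$. Let $\{\rho_a\}$ be a locally finite smooth partition of unity subordinate to a cover by such sets $V_a$. Put
$$c(z,x)=r\Bigl(\sum_a\rho_a(z)\,c_a(x)\Bigr).$$
The sum is defined on the open set of $(z,x)$ such that $x\in U_a$ whenever $z$ lies in the support of $\rho_a$. It is locally independent of $x$. On $I_n$ it lies within $\epsilon(z,x)$ of $x$, by convexity.
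\end{proof}

\begin{prop}\label{hprin}
Pairs subordinate to $(J,s)$ exist, and any two are joined by an admissible path.
\end{prop}

\begin{proof}
We begin with a general construction. Suppose that the following data are given, smoothly in $(z,y)$ near $I_n$:
\begin{itemize}
\item a complex structure $j_{z,y}$ on $T_yX$ and a vector $\sigma_{z,y}$ as above;
\item a map $\psi_{z,y}$ from a neighborhood of $y$ to $T_yX$ that sends $y$ to $0$ and whose differential at $y$ is the identity.
\end{itemize}
Regard $(j_{z,y},\sigma_{z,y})$ as a translation invariant complex structure and section of $T\otimes K$ on the vector space $T_yX$. Let $c$ be a fine center function. For $(z,x)$ near $I_n$, the map $\psi_{z,y}$ with $y=c(z,x)$ is a local diffeomorphism at $x$. Define $(J_z,s_z)$ near $x$ as the pull back of $(j_{z,y},\sigma_{z,y})$ by this map. Since $c$ is locally a function of $z$ alone, this is a well-defined relative complex structure with a field.

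For existence, choose a Riemannian metric and take $j_{z,y}=J_y$, $\sigma_{z,y}=s(y)$ and $\psi_{z,y}=\exp_y^{-1}$. Moving $y$ from $c(z,x)$ to $x$ along the short geodesic deforms the resulting linear pair to that of $(J,s)$. If $c$ is fine, this homotopy is admissible, with $A$ any prescribed compact neighborhood of the zeros of $s$.

For uniqueness, let $(\bJ^i,\bs^i)$, $i=0,1$, be subordinate to $(J,s)$. Put $j^i_{z,y}=J^i_z(y)$ and $\sigma^i_{z,y}=s^i_z(y)$. Choose local holomorphic coordinates $\varphi^a_z$ for $\bJ^i$ and a subordinate partition of unity $\rho_a$ near $I_n$. As in \cite[Section 2.3]{Li}, set
$$\psi^i_{z,y}(x)=\sum_a\rho_a(z,y)\,(d_y\varphi^a_z)^{-1}\bigl(\varphi^a_z(x)-\varphi^a_z(y)\bigr).$$
This map is holomorphic in $x$ with respect to $J^i_z$ and $j^i_{z,y}$. So our construction, applied to $(j^i,\sigma^i,\psi^i)$, returns the structure $\bJ^i$ itself, with a new field $\tilde\bs^i$. If $c$ is fine, then $|\tilde s^i_z(x)-s^i_z(x)|<|s^i_z(x)|$ for all $(z,x)\in I_n$ with $x$ outside some compact set. The linear path from $\bs^i$ to $\tilde\bs^i$ is then admissible.

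By assumption, $(j^0,\sigma^0)$ and $(j^1,\sigma^1)$ are joined over $I_n$ by an admissible homotopy $(j^t,\sigma^t)$. This is a section of a bundle whose fibers are manifolds. Hence we may extend it to a neighborhood of $I_n$ and make it smooth by a small approximation, keeping its ends and its admissibility. Put $\psi^t=(1-t)\psi^0+t\psi^1$. Since $[0,1]$ is compact, a single fine center function serves for all $(j^t,\sigma^t,\psi^t)$. It gives an admissible path from $(\bJ^0,\tilde\bs^0)$ to $(\bJ^1,\tilde\bs^1)$. We reparameterize the three paths to be constant near their ends and concatenate them.
\end{proof}

\subsection{The definition}

Fix a pair $(\bJ,\bs)$ subordinate to $(J,s)$.

\begin{defi}
We let $X^{[n]}$ be the set of pairs $(z,Z)$, where $z\in X^{(n)}$ and $Z$ is a zero-dimensional subscheme of the complex manifold $(W_z,J_z)$ whose cycle is $z$. We put $\pi(z,Z)=z$.
\end{defi}

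A \emph{chart} consists of open sets $U\subset X$ and $V\subset U^{(n)}$ with $V\times U\subset W$, and a smooth family of $J_z$--holomorphic open embeddings $\varphi_z\colon U\to\CC^d$, $z\in V$. Every cycle lies in a chart: take coordinates near each point of its support and translate their images apart. Put $\Phi(z)=\varphi_z(z)\in(\CC^d)^{(n)}$. The map $(z,Z)\mapsto(z,\varphi_z(Z))$ is a bijection
\begin{equation}\label{chart}
\pi^{-1}(V)\cong V\times_{(\CC^d)^{(n)}}\Hilb^n(\CC^d).
\end{equation}
By the next lemma these bijections define a topology on $X^{[n]}$. It is Hausdorff, and $\pi$ is proper.

\begin{lemm}\label{cont}
Let $U\subset\CC^d$ be open and let $h_p\colon U\to\CC^d$ be a continuous family of holomorphic open embeddings. The induced maps $\Hilb^n(U)\to\Hilb^n(\CC^d)$, and their differentials on the Zariski tangent spaces, are jointly continuous in $p$ and in their argument.
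\end{lemm}

\begin{proof}
For $Z$ near $Z_0$, identify $\cO_Z$ with $\CC^n$ holomorphically in $Z$. Let $B_i$ be the matrix of multiplication by the $i$-th coordinate, and let $v$ be the class of $1$. The class of a holomorphic function $f$ on $U$ is
\begin{equation}\label{cauchy}
f(B)v=\sum_{x\in|Z_0|}\frac1{(2\pi i)^d}\int_{\Gamma_x}f(w)\,(w_1-B_1)^{-1}\cdots(w_d-B_d)^{-1}v\;dw,
\end{equation}
where $\Gamma_x$ is the distinguished boundary of a small polydisc around $x$. The right side is defined and holomorphic for all nearby $(B,v)$, commuting or not. It and its derivative in $(B,v)$ are jointly continuous in $(f,B,v)$.

Now $\Hilb^n(\CC^d)$ is a locally closed subscheme of the Grassmannian of $n$--dimensional quotients of the space of polynomials of degree at most $n$. The point $h_p(Z)$ is the quotient $g\mapsto(g\circ h_p)(B)v$. The lemma follows.
\end{proof}

We call a chart \emph{good} if the map
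$$\tilde\Phi(x_1,\dots,x_n)=(\varphi_z(x_1),\dots,\varphi_z(x_n)),\qquad z=x_1+\dots+x_n,$$
is a smooth open embedding of the preimage of $V$ in $X^n$, and $\Phi$ preserves the orientations of the strata. In a good chart, \eqref{chart} identifies $\pi^{-1}(V)$ with the open subset of $\Hilb^n(\CC^d)$ lying over $\Phi(V)$.

For a path, the same definitions give a space over $X^{(n)}\times\RR$, which we call its \emph{total space}. Here we require $(\tilde\Phi,t)$ to be an open embedding. Good charts then identify the total space locally with $\Hilb^n(\CC^d)\times\RR$, over $\RR$.

\begin{lemm}\label{good}
Good charts cover $X^{(n)}$. For a path, they cover $X^{(n)}\times\RR$.
\end{lemm}

\begin{proof}
Take a chart at $z_0=\sum m_ip_i$ in which $U$ is a disjoint union of neighborhoods $U_i$ of the points $p_i$. Put $\delta(z,x)=\varphi_z(x)-\varphi_{z_0}(x)$. On $U_i$, replace $\varphi_z$ by its translate
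$$\varphi_z-\frac1{m_i}\sum_{x_l\in U_i}\delta(z,x_l).$$
After shrinking $U$ and $V$, this is again a chart.

Let $x^0\in X^n$ lie over $z_0$. Because $\delta(z_0,\cdot)=0$, the differential of $\delta(z,x_l)$ at $x^0$ is the same for all $l$ with $x_l^0=p_i$. Hence, in the coordinates $\varphi_{z_0}$, the new map $\tilde\Phi$ has differential the identity at $x^0$. It is therefore an open embedding near $x^0$, and by equivariance near the orbit of $x^0$. It preserves each partial diagonal, and its restriction there has differential close to the identity, so preserves orientation. The coordinates $\varphi_{z_0}$ are positively oriented because $\bJ$ is subordinate to $J$. For a path, use the same formula with $(z_0,t_0)$ in place of $z_0$.
\end{proof}

\subsection{Independence of the choices}

\begin{proof}[Proof of Theorem~\ref{A}]
The local description follows from Lemma~\ref{good}. If $J$ is integrable, we may take $J_z=J$, and then $X^{[n]}=\Hilb^n(X)$. Being subordinate to $J$ depends only on the homotopy class of $J$. By Proposition~\ref{hprin}, it remains to prove that along a path the topological type of $\pi\colon X^{[n]}_t\to X^{(n)}$ is locally constant in $t$.

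Cover $X^{(n)}\times\{t_0\}$ by finitely many good charts $V_1,\dots,V_k$ of the path. In the $a$-th chart, translation in the factor $\RR$ of $\Hilb^n(\CC^d)\times\RR$ is a local flow on $\pi^{-1}(V_a)$. It maps fibers of $\pi$ bijectively to fibers. The flow it induces on $V_a$ comes from a smooth equivariant local flow on $X^n\times\RR$.

Let $\{\rho_a\}$ be a smooth partition of unity on $X^{(n)}\times\{t_0\}$ subordinate to this cover. Given $(z,Z)\in X^{[n]}_{t_0}$, apply the $k$ flows in turn, the $a$-th one for time $u\rho_a(z)$. Here $z$ is always the initial cycle, and a step of time zero is the identity. By compactness this is defined for all small $|u|$, and it gives a continuous map
$$g_u\colon X^{[n]}_{t_0}\longrightarrow X^{[n]}_{t_0+u}.$$
The induced map of $X^{(n)}$ lifts to an equivariant map $G_u\colon X^n\to X^n$, jointly smooth in $u$ and the point, with $G_0$ the identity. So $G_u$ is a diffeomorphism for small $|u|$. Since $g_u$ is bijective on fibers, it is then a continuous bijection of compact Hausdorff spaces.
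\end{proof}

\section{Obstruction sheaves}

From now on $d=3$.

\subsection{The obstruction sheaf and the cone of a complex threefold}

Let $U$ be a complex threefold, let $\cZ\subset U\times\Hilb^n(U)$ be the universal subscheme, and let $p$ be the projection to $\Hilb^n(U)$. The obstruction sheaf of Donaldson--Thomas theory is
$$\Ob=p_*\mathcal Ext^3(\cO_\cZ,\cI_\cZ),$$
see \cite[Lemma 3.1]{Li}. We write $\Ob_Z$ for its fiber at $Z$. Let $\cT\to\Hilb^n(U)$ be the associated linear space. By relative Serre duality it parameterizes the elements of
$$\cT_Z=\Ob_Z^\vee=\Hom(\cI_Z,\cO_Z\otimes K_U).$$
Thus a holomorphic volume form identifies $\cT$ with the total space of the Zariski tangent spaces.

A \emph{holomorphic presentation} is a surjection $F\to\Ob$ from a holomorphic vector bundle over an open subset of $\Hilb^n(U)$. It embeds $\cT$ as a closed subspace of $F^\vee$. It is \emph{minimal at} $Z$ if $F_Z\to\Ob_Z$ is bijective. Minimal presentations exist, and near $Z$ every holomorphic presentation surjects onto a minimal one, compatibly with the maps to $\Ob$.

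The obstruction theory provides a normal cone $C_F\subset F$, with multiplicities, of pure complex dimension $\rk F$. We denote its cycle by $[C_F]$. We use the following properties, for which see \cite[Sections 3, 4.1, 5.1 and 7]{Li}.
\begin{itemize}
\item[(C1)] If $F'\to F$ is a surjection of holomorphic presentations, then $[C_{F'}]$ is the pull back of $[C_F]$.
\item[(C2)] The sheaf $\Ob$ and the cycles $[C_F]$ are compatible with holomorphic open embeddings of threefolds.
\item[(C3)] On $\Hilb^a(U_1)\times\Hilb^b(U_2)\subset\Hilb^{a+b}(U_1\sqcup U_2)$, the obstruction sheaf is the direct sum, and the cone cycle is the product, of those of the factors.
\end{itemize}
Applying (C1) to minimal presentations, we see that there are subsets $\fc_Z\subset\Ob_Z$ such that the support of every $C_F$ is the union of the preimages of the $\fc_Z$.

\subsection{Cosections}

A holomorphic section $\sigma$ of $T_U\otimes K_U$ is a derivation from $\cO_U$ to $K_U$. It defines an element
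$$\theta_\sigma(Z)\in\cT_Z,\qquad \theta_\sigma(Z)(f)=\sigma(f)|_Z\quad\text{for }f\in\cI_Z.$$

\begin{lemm}\label{cosec}
The linear function $\theta_\sigma(Z)$ on $\Ob_Z$ vanishes on $\fc_Z$. It is non-zero if $\sigma$ is non-zero at some point of $Z$.
\end{lemm}

\begin{proof}
The element $\theta_\sigma(Z)$ depends only on $\sigma|_Z$. By (C2) we may assume that $U=\CC^3$ and that $\sigma$ is polynomial. Then $\theta_\sigma$ is an algebraic homomorphism $\Ob\to\cO$. Kiem and Li \cite[Section 4]{KL} proved that, for any perfect obstruction theory, the support of the normal cone lies in the kernel of such a homomorphism wherever the homomorphism is surjective. At the other points the first assertion is trivial.

Use the standard volume form to view $\sigma$ as a vector field. Up to sign, $\theta_\sigma(Z)$ is the velocity of $Z$ under its flow. Let $\sum m_xx$ be the cycle of $Z$. For a polynomial $g$, the trace of multiplication by $g$ on $\cO_Z$ is a regular function on the Hilbert scheme. Its derivative along $\theta_\sigma(Z)$ is $\pm\sum m_x\,\sigma(g)(x)$. If some $\sigma(x)\ne0$, this is non-zero for a suitable $g$.
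\end{proof}

\subsection{The almost complex case}

For $(z,Z)\in X^{[n]}$ we define $\cT_Z$, $\Ob_Z$ and $\fc_Z$ using the complex threefold $(W_z,J_z)$. A good chart identifies the union $\cT$ of the spaces $\cT_Z$ locally with the linear space over $\Hilb^n(\CC^3)$.

Consider a change of charts $h_z=\varphi'_z\circ\varphi_z^{-1}$. On $\cT_Z$ it acts by the differential of the map of Hilbert schemes induced by $h_z$, with $z$ held fixed, combined with multiplication by the inverse of the Jacobian of $h_z$. The first operation is continuous by Lemma~\ref{cont}. The second is continuous by \eqref{cauchy}, because the bundle of algebras $p_*\cO_\cZ$ acts holomorphically on $\cT$. So $\cT\to X^{[n]}$ has a well-defined topology.

The field $\bs$ gives a section
$$\theta\colon X^{[n]}\longrightarrow\cT,\qquad\theta(z,Z)=\theta_{s_z}(Z).$$
It is continuous by \eqref{cauchy}: if $s_z=\sum a_i\partial_i$ in a chart, then $\theta=\sum a_i\theta_{\partial_i}$. If $s_z(x)\neq0$ for $x\in|z|-A$, then by Lemma~\ref{cosec}
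\begin{equation}\label{zeros}
\{\theta=0\}\subset\pi^{-1}(A^{(n)}).
\end{equation}
In particular $\theta$ has compact zero set. The same constructions apply to the total space of an admissible path, where the zero set of $\theta$ is proper over $\RR$.

\section{Representing virtual cycles}

\subsection{Continuous presentations}

Let $O$ be an open subset of $X^{[n]}$, or of the total space of a path. A \emph{section of} $\Ob$ over $O$ is a continuous function on $\cT|_O$ that is complex linear on the fibers. A \emph{presentation} over $O$ is a continuous complex vector bundle $E$ with a continuous, fiberwise linear injection $\cT|_O\to E^\vee$. Dually it gives surjections $E_o\to\Ob_o$ for $o\in O$. We let $C_E\subset E$ be the union of the preimages of the sets $\fc_o$. A map of presentations is a continuous bundle map that commutes with these surjections.

A presentation exists near any compact set. Indeed, take finitely many trivial holomorphic presentations $F_a$ in good charts, multiply the maps $\cT\to F_a^\vee$ by cut-off functions, and form their direct sum.

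\begin{lemm}\label{lift}
Every section of $\Ob$ lifts to a continuous section of any presentation $E$. Consequently there is a map from any presentation to any other.
\end{lemm}

\begin{proof}
Let $\xi$ be the section and let $L_o\subset E_o$ be the affine space of lifts of $\xi(o)$. Michael's theorem \cite{Mi} says that a lower semicontinuous family of non-empty closed convex subsets of a Banach space, over a paracompact base, has a continuous selection. So, locally, it suffices to check that $o\mapsto L_o$ is lower semicontinuous.

Choose a metric on $E$. The unit sphere bundle of $\cT$ is proper over $O$, because $\cT$ is locally a closed linear subspace of a vector bundle. Let $e$ be a local section of $E$ with $e(o_0)\in L_{o_0}$. The function $\xi-e$ vanishes on $\cT_{o_0}$. By properness, its norm on $\cT_o$ tends to zero as $o\to o_0$. This norm is the distance from $e(o)$ to $L_o$, which proves lower semicontinuity.

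For the second assertion, lift the members of a local frame. In both cases the local solutions are glued by a partition of unity.
\end{proof}

\subsection{The fundamental class of the cone}

We first work in a single chart.

\begin{lemm}\label{local}
Let $E$ be a presentation over an open subset of $\Hilb^n(\CC^3)$. Then $C_E$ is closed in $E$ and has pure dimension $2\rk E$. There is a unique system of classes $[C_E]$ of this degree that is compatible with restriction to open sets and with pull back by surjections of presentations, and that gives the cone cycle for holomorphic presentations.

The same holds over $\Hilb^n(\CC^3)\times\RR$, in dimension $2\rk E+1$, starting from the classes $[C_F]\times[\RR]$. There $[C_E]$ is the unique class whose slice at each $t$ is the class of the restricted presentation.
\end{lemm}

\begin{proof}
Let $F$ be a holomorphic presentation that is minimal at $Z$. Lemma~\ref{lift} gives a map $\lambda\colon E\to F$. It is surjective at $Z$, hence near $Z$. There $C_E=\lambda^{-1}(C_F)$ is a complex vector bundle over $C_F$. This proves the first assertion, and forces the local definition $[C_E]=\lambda^*[C_F]$.

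By (B1), it remains to compare the classes given by two surjections $\lambda_i\colon E\to F_i$, $i=0,1$, onto holomorphic presentations, near an arbitrary point $Z'$. By (C1) we may compose both with holomorphic surjections onto one presentation $F$ that is minimal at $Z'$. Then $\lambda_0=\lambda_1$ at $Z'$. So the maps of presentations $\lambda_u=(1-u)\lambda_0+u\lambda_1$, for $-1<u<2$, are all surjective near $Z'$. Each satisfies $\lambda_u^{-1}(C_F)=C_E$. By (B3) they define the same class.

The proof with a parameter is the same, and the last assertion follows from (B2).
\end{proof}

The changes of charts on $X^{[n]}$ are not holomorphic, so the next statement needs more than (C2).

\begin{prop}\label{glue}
Let $E$ be a presentation over an open subset of $X^{[n]}$, or of the total space of a path. The classes given by Lemma~\ref{local} in the good charts agree on overlaps. They therefore define a class $[C_E]$.
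\end{prop}

\begin{proof}
By the last assertion of Lemma~\ref{local}, it suffices to treat $X^{[n]}$. For a stratum $S\subset X^{(n)}$, let $C_E^S$ be the interior in $C_E$ of the part lying over $S$. Its formation commutes with pull back by surjections of presentations. In particular, like $C_E$, it is a union of preimages of subsets of the spaces $\Ob_Z$.

The number of points of $|z|$ is a bounded, lower semicontinuous function on $C_E$. It is therefore locally constant on a dense open subset, and this subset is the union of the $C_E^S$. By (B1) we need only compare the two classes on each $C_E^S$.

The map $C_E^S\to S$ is locally the projection of a product. To see this we may work in $\Hilb^n(\CC^3)$, near a cycle with $k$ distinct points. Translating the $k$ clusters separately identifies the Hilbert scheme locally with $(\CC^3)^k\times H'$, where $H'$ is a product of Hilbert schemes of subschemes with center of mass zero. By (C2) and (C3), the obstruction sheaf and the cone are pulled back from $H'$. The map to $S$ is the projection to $(\CC^3)^k$. Thus by (B2) we need only compare the slices of the two classes at each $z_0\in S$.

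Let $\varphi$ and $\varphi'$ be the two charts, and shrink them around $z_0$. Compose $\varphi'$ with the fixed biholomorphism $\varphi_{z_0}\circ(\varphi'_{z_0})^{-1}$. By (C2) this does not change the class it defines. So we may assume that $\varphi_{z_0}=\varphi'_{z_0}$. The two charts now identify the fiber $\pi^{-1}(z_0)$, and the space $\cT$ over it, with the same fiber in $\Hilb^n(\CC^3)$ in the same way.

Take a point $Z$ of this fiber and a holomorphic presentation $F$ on $\Hilb^n(\CC^3)$ that is minimal at $Z$. Choose surjections $\lambda,\lambda'\colon E\to F$ near $Z$, one in each chart. Let $\gamma$ be the slice at $\Phi(z_0)$ of the restriction of $[C_F]$ to the open set corresponding to $S$. Both charts preserve the orientation of $S$. Hence the two slices to be compared are the pull backs of $\gamma$ by the restrictions of $\lambda$ and $\lambda'$ to the fiber.

These restrictions commute with the same maps to $\Ob$, and they agree at $Z$. As in the previous proof, the segment between them consists of surjections near $Z$, and all of them have the same preimage of the support of $\gamma$. By (B3) the two slices are equal.
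\end{proof}

\subsection{Cycles defined by sections}

For a section $\xi$ of $\Ob$ over $X^{[n]}$, put
$$D(\xi)=\{o\in X^{[n]}\mid\xi(o)\in\fc_o\}.$$
If $\tilde\xi$ is a lift of $\xi$ to a presentation $E$, then $D(\xi)=\tilde\xi^{-1}(C_E)$. So $D(\xi)$ is closed.

Suppose that $D(\xi)$ is compact, and choose $E$ and $\tilde\xi$ near it. The pull back of $E$ to $C_E$ has the section $v\mapsto v-\tilde\xi$, whose zero set is homeomorphic to $D(\xi)$. Pulling back the Thom class by this section gives a class in $H_c^{2\rk E}(C_E,\ZZ)$. We cap it with $[C_E]$ and project, obtaining
$$[\xi]\in H_0(X^{[n]},\ZZ).$$

\begin{lemm}\label{deg}
The class $[\xi]$ is independent of $E$ and $\tilde\xi$, and depends only on the data near $D(\xi)$. Let $\xi$ be a section over the total space of a path, with $D(\xi)$ proper over $\RR$. Then $\deg[\xi_t]$ is independent of $t$. If the path is constant, so is the class $[\xi_t]$.
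\end{lemm}

\begin{proof}
Two lifts are joined by a segment of lifts, along which the zero set stays compact. Given presentations $E$ and $E'$, choose a map $\lambda\colon E'\to E$. Then $(1,\lambda)\colon E\oplus E'\to E$ is a surjection of presentations, so $[C_{E\oplus E'}]$ is the pull back of $[C_E]$. By the Thom isomorphism for its kernel, the lifts $(\tilde\xi,0)$ and $\tilde\xi$ give the same class. By symmetry $E$ and $E'$ give the same class. Locality is clear from the construction.

For a path, restrict to a bounded open interval $I$ and choose a presentation near $D(\xi)$ there. The same cap product is a Borel--Moore class of degree one whose support is proper over $I$. Its slice at $t$ is $[\xi_t]$. Its image in $H_1^{BM}(I)=\ZZ$ is therefore $\deg[\xi_t]$ for every $t\in I$. For a constant path, apply this to each connected component of $X^{[n]}$.
\end{proof}

\subsection{The virtual cycle}

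Call a section $\xi$ of $\Ob$ \emph{positive} if $\re\xi(\theta)\geq0$ everywhere and $\re\xi(\theta)>0$ outside a compact set. By Lemma~\ref{cosec}, $D(\xi)$ is contained in that compact set.

Near a point where $\theta\neq0$ there is a local section with $\re\xi(\theta)>0$. By a partition of unity, positive sections therefore exist, and the compact set may be any compact neighborhood of $\{\theta=0\}$. Positive sections form a convex set. By Lemma~\ref{deg} they all define the same class.

\begin{defi}
We put $[X^{[n]}]\vir_s=[\xi]$ for a positive section $\xi$. If $X$ is closed, this class equals $[\xi]$ for every section $\xi$, including zero, and we denote it by $[X^{[n]}]\vir$.
\end{defi}

\begin{prop}\label{inv}
The series
$$\DT(X,J,s)=\sum_{n\geq0}\deg[X^{[n]}]\vir_s\,q^n\in1+q\ZZ[[q]]$$
is independent of the chosen subordinate pairs. It is unchanged by homotopies of $(J,s)$ during which the zeros of $s$ remain in a compact set. If $X$ is a compact complex threefold, it is the usual zero-dimensional Donaldson--Thomas series.
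\end{prop}

\begin{proof}
Join two subordinate pairs by an admissible path, using Proposition~\ref{hprin}. By \eqref{zeros} there is a compact set $A'\subset X$ and a section $\xi$ on the total space with $\re\xi(\theta)\ge0$, the inequality being strict outside $\pi^{-1}((A')^{(n)}\times\RR)$. Lemma~\ref{deg} gives the first assertion. The second holds because homotopic pairs $(J,s)$ have the same subordinate pairs.

If $X$ is compact and $J$ is integrable, take $J_z=J$ and $s_z=0$. Then $X^{[n]}=\Hilb^n(X)$, with its own obstruction sheaf and cone. For projective $X$, take a global holomorphic presentation $F$ and $\xi=0$. Our class is then the intersection of $[C_F]$ with the zero section, which is the definition of \cite{LT,BF1}. For general $X$, the cycle of \cite[Section 7]{Li} counts the intersections of the cone with a transversal section $\xi$ of $\Ob$, with signs and multiplicities. That count is $[\xi]$.
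\end{proof}

\section{Proof of the main theorems}

It remains to compute $\DT(X,J,s)$. We need two further properties of this series.

\begin{lemm}\label{exc}
If an open set $U\subset X$ contains all zeros of $s$, then $\DT(X,J,s)=\DT(U,J,s)$.
\end{lemm}

\begin{proof}
Let $A\subset U$ be a compact neighborhood of the zeros. By the proof of Proposition~\ref{hprin}, there is a pair $(\bJ,\bs)$ that is subordinate to $(J,s)$ with this compact set $A$. Its restriction over $U^{(n)}$ is subordinate to $(J,s)|_U$, and for this restriction $U^{[n]}=\pi^{-1}(U^{(n)})$.

By \eqref{zeros}, there is a positive section $\xi$ on $X^{[n]}$ with $\re\xi(\theta)>0$ outside a compact subset of $U^{[n]}$. Its restriction to $U^{[n]}$ is positive, and $D(\xi)\subset U^{[n]}$. So both virtual cycles have degree $\deg[\xi]$.
\end{proof}

\begin{lemm}\label{mult}
If $X=X_1\sqcup X_2$, then $\DT(X,J,s)=\DT(X_1,J,s)\,\DT(X_2,J,s)$.
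\end{lemm}

\begin{proof}
Choose subordinate pairs on $X_1$ and $X_2$ for every number of points. For $z=z_1+z_2\in X_1^{(a)}\times X_2^{(b)}$, use $(J_{z_i},s_{z_i})$ on $X_i$. This defines a subordinate pair on $X$, for which
$$X^{[n]}=\coprod_{a+b=n}X_1^{[a]}\times X_2^{[b]}.$$
Let $\xi_i$ be positive sections on the factors, and let $E_i$ be presentations near $D(\xi_i)$. Then $\xi=\xi_1\oplus\xi_2$ is positive. By (C3) we have $D(\xi)=D(\xi_1)\times D(\xi_2)$ and $[C_{E_1\oplus E_2}]=[C_{E_1}]\times[C_{E_2}]$. Thom classes are multiplicative, so $[\xi]=[\xi_1]\times[\xi_2]$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{B} and \ref{C}]
Let $J_0$ be the standard structure on $\CC^3$, and view sections of $T\otimes K$ as maps $\CC^3\to\CC^3$. The sections $s_+(w)=w$ and $s_-(w)=\bar w$ have indices $1$ and $-1$. Put
$$F_\pm=\DT(\CC^3,J_0,s_\pm).$$

By Proposition~\ref{inv} we may perturb $s$ on a compact set so that it has finitely many zeros, all non-degenerate. Say $a$ of them have index $1$ and $b$ have index $-1$. By Lemmas~\ref{exc} and \ref{mult}, $\DT(X,J,s)$ is the product of the series of small disjoint balls around the zeros.

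On such a ball choose coordinates $w$, centered at the zero, with $J(0)=J_0$. The homotopy $(J(tw),t^{-1}s(tw))$ deforms $(J,s)$ to $(J_0,ds_0)$, and the origin remains the only zero. Since $GL_6(\RR)$ has two components, the real linear isomorphism $ds_0$ can be deformed through isomorphisms to $s_+$ or $s_-$, according to its index. By Proposition~\ref{inv} and Lemma~\ref{exc}, the series of the ball is $F_+$ or $F_-$. Thus
\begin{equation}\label{prod}
\DT(X,J,s)=F_+^{\,a}F_-^{\,b}.
\end{equation}

Now take a non-zero constant section on $\CC^3$. Its series is $1$, since for $n>0$ the section $\theta$ vanishes nowhere and we can choose $\xi$ with $D(\xi)$ empty. A compactly supported homotopy turns it into a section with exactly two zeros, non-degenerate and of opposite indices. So \eqref{prod} gives $F_+F_-=1$. Hence in general
$$\DT(X,J,s)=F_+^{\,\ind(s)}.$$

Finally take $X=\PP^3$, for which $c_3(T_X\otimes K_X)=c_3-c_1c_2=-20$. By Proposition~\ref{inv} and the toric case of \eqref{mac}, proved in \cite{MNOP}, we have $F_+^{-20}=M(-q)^{-20}$. Both $F_+$ and $M(-q)$ have constant term $1$, so $F_+=M(-q)$. This proves Theorem~\ref{C}. For closed $X$ we have $\ind(s)=c_3(T_X\otimes K_X)$, and Theorem~\ref{B} follows.
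\end{proof}

\section{The cases of complex and weakly complex manifolds}

Theorem~\ref{A} also says something about ordinary Hilbert schemes: their topology does not see the complex structure beyond its homotopy class. In real dimension six this class is easy to detect. On a closed oriented six-manifold with torsion-free homology, an almost complex structure inducing the orientation is determined up to homotopy by its first Chern class \cite{Wa}. We obtain the following.

\begin{coro}
Let $X$ and $X'$ be compact complex threefolds with torsion-free homology. Suppose that an orientation preserving diffeomorphism between them identifies their first Chern classes. Then $\Hilb^n(X)$ and $\Hilb^n(X')$ are homeomorphic for every $n$.
\end{coro}

For example, this applies to the products with $\PP^1$ of the Barlow surface and of the blow-up of $\PP^2$ in eight points. By Ruan \cite{Ru} these threefolds satisfy the hypothesis, although they are not symplectically deformation equivalent.

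Lastly, Theorem~\ref{C} covers the weakly complex manifolds that appear in the cobordism argument of \cite{Li}. Let $X$ be a closed connected six-manifold with a complex structure on its stable tangent bundle. This structure is represented by a complex bundle $T'$ of rank three. For $p\in X$, the manifold $X-p$ has the homotopy type of a complex of dimension at most five. Over it, the stable isomorphism between $T_X$ and $T'$ therefore comes from an isomorphism of real bundles, and $X-p$ becomes almost complex.

Choose a section $s$ of $T'\otimes(\det T')^{-1}$ with $s(p)\neq0$. Its zero set in $X-p$ is compact, and its index is the Chern number $c_3-c_1c_2$ of the weakly complex manifold $X$. By Theorem~\ref{C}, for all such choices,
$$\sum_{n\geq0}\deg[(X-p)^{[n]}]\vir_s\,q^n=M(-q)^{(c_3-c_1c_2)[X]}.$$

\end{document}
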